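# On the critical behaviour of the sub–Ohmic spin–boson model

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove that the zero temperature transition of the spin–boson model with spectral function $J(\omega)\propto\omega^s$ is continuous for every $0<s<1$, and we determine the critical response to a bias. Its exponent is $\delta=3$ for $s\le 1/2$ and $\delta=(1+s)/(1-s)$ for $s>1/2$. In the second range the critical fluctuations are not Gaussian. We also obtain the imaginary time correlation function and, for $s\neq1/2$, the equation of state in the untrapped phase, up to constant factors and uniformly up to the transition. No small parameter is needed.

---

A two–level system coupled to a bath of oscillators is the simplest setting in which dissipation competes with tunneling [1]. With a bias $h\ge0$ its Hamiltonian is

$$H=-\frac{\Delta_0}{2}\sigma_x-h\sigma_z+\frac12\sigma_z\sum_k\lambda_k(b_k^\dagger+b_k)+\sum_k\omega_kb_k^\dagger b_k .\tag{1}$$

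We consider the sub–Ohmic bath $J(\omega)=\sum_k\lambda_k^2\delta(\omega-\omega_k)=K^{1-s}\omega^s\theta(\omega_c-\omega)$ with $0<s<1$. We set $\omega_c=1$ and $K^{1-s}=2\alpha$. The tunneling frequency $\Delta_0>0$ is arbitrary.

Spohn and Dümcke related this model to an Ising model on the real line [2, 3]. Using flow equations, Kehrein and Mielke [4] found a transition from an untrapped to a trapped state at nonzero coupling. They also obtained a $t^{-1-s}$ decay of correlations in the untrapped state, and their approximation indicated a discontinuous transition.

Numerical renormalization later pointed to a continuous transition [5], but the exponents became controversial. Non–classical values were proposed for all $s$ and then withdrawn for $s<1/2$ [6]. Classical values were proposed for all $s$ as well [7]. The best numerical evidence [8, 9] supports the prediction for the long–range Ising chain [10], in which the behaviour changes at $s=1/2$.

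Much less has been proved. The susceptibility is finite at weak coupling [11]. Betz, Hinrichs, Kraft and Polzer showed that the ground state disappears at strong coupling, and left the behaviour at the threshold open [12]. For the Ohmic bath, Bhattacharya recently determined the jump of the order parameter [13].

For the discrete Ising chain one knows sharpness [14], continuity [15], the critical two–point function [16] and classical exponents for $s<1/2$ [17]. Non–classical exponents have been constructed for weakly coupled $\varphi^4$ models with $s$ slightly above $1/2$ [18]. Hutchcroft determined $\delta$ for long–range percolation in low effective dimension [19]. Scaling relations and non–Gaussianity have lately been announced for the three–dimensional Ising model (see [20] and the preprints cited there). To our knowledge, $\delta=(1+s)/(1-s)$ for $1/2<s<1$ has been proved neither for (1) nor for the Ising chain.

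In this letter we prove it for (1). Let $M(\alpha,h)$ be the zero temperature limit of $\langle\sigma_z\rangle$ for $h>0$, and define

$$M(\alpha,0)=\lim_{h\downarrow0}M(\alpha,h),\qquad \chi(\alpha)=\lim_{h\downarrow0}\frac{M(\alpha,h)}h,\qquad \alpha_c=\sup\{\alpha:M(\alpha,0)=0\},$$

$$\delta=\max\Big\{3,\ \frac{1+s}{1-s}\Big\}.$$

Let $G(t)$ be any pointwise limit of the imaginary time autocorrelation function of $\sigma_z$ at $h=0$, along a sequence of inverse temperatures $\beta\to\infty$. We shall see that $0<\alpha_c<\infty$. Fix $\alpha_0\in(0,\alpha_c)$. Positive constants $c,C$ depend only on $s,\Delta_0,\alpha_0$, and $\asymp$ means equality up to such factors. Our results are the following.

(i) For $s\ne1/2$, $\alpha_0\le\alpha\le\alpha_c$ and $0<h\le1$,

$$M(\alpha,h)\asymp\min\{\chi(\alpha)h,\ h^{1/\delta}\}.\tag{2}$$

Moreover $\chi(\alpha_c)=\infty$, so that $M(\alpha_c,h)\asymp h^{1/\delta}$. For $s=1/2$ the lower bounds remain valid and $M\le Ch^{1/3}\ln^2(e/h)$.

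(ii) The transition is continuous and there is no intermediate phase:

$$\sqrt{1-(\alpha_c/\alpha)^{2/5}}\le M(\alpha,0)\le C(\alpha-\alpha_c)^{1/(\delta-1)}\qquad(\alpha\ge\alpha_c),\tag{3}$$

$$\frac{s}{\alpha_c-\alpha}\le\chi(\alpha)\le C(\alpha_c-\alpha)^{-(\delta-1)/2}\qquad(\alpha_0\le\alpha<\alpha_c).\tag{4}$$

For $s<1/2$ these bounds give the exponents $1/2$ and $1$. For $s=1/2$ they hold with $\delta$ replaced by any fixed number larger than 3.

(iii) For all $s\in(0,1)$, $\alpha_0\le\alpha\le\alpha_c$ and $t\ge1$,

$$G(t)\asymp\min\{t^{s-1},\ \chi^2t^{-1-s}\}.\tag{5}$$

(iv) For $s>1/2$ and $\alpha=\alpha_c$, every scaling limit of the time–integrated spin is nondegenerate and not Gaussian. The scaling is specified below Eq. (24).

(v) One has $\alpha_c\ge s\Delta_0/2$, and the ratio of the two sides tends to 1 as $s\to0$.

The new step is the upper bound in (2). We show that the modes below a frequency $\Lambda$ act as a static field, up to an energy of order $\Lambda$. The Lee–Yang theorem for the remaining modes then limits how fast the effective potential can flatten near its minimum. The other bounds combine this step with known Ising techniques, which we adapt to continuous time.

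We begin with the Ising representation. Integrating out the bath gives, up to a factor independent of $h$, the partition function [2, 3]

$$Z_\beta(h)=\mathbb E\exp\Big(\frac12\int_0^\beta\!\!\int_0^\beta W_\beta(t-u)\sigma_t\sigma_u\,dt\,du+h\int_0^\beta\sigma_t\,dt\Big).\tag{6}$$

Here $\sigma_t=\pm1$ is a periodic path that flips at rate $\Delta_0/2$, and $W_\beta(t)=\sum_nW(t+n\beta)$. The kernel and its Fourier transform are

$$W(t)=\frac\alpha2\int_0^1\omega^se^{-\omega|t|}d\omega,\qquad \hat W(\nu)=\alpha\int_0^1\frac{\omega^{1+s}}{\omega^2+\nu^2}\,d\omega .$$

Since $W$ is integrable, the pressure $p(h)=\lim\beta^{-1}\ln Z_\beta(h)$ exists. It is even and convex.

At fixed $\beta$, (6) is the limit of Ising ferromagnets on a ring with spacing $\varepsilon\to0$ [2, 11]. Their field is $\varepsilon h$. Their couplings are $V_{xy}=\varepsilon^2W_\beta(x-y)$, with $-\frac12\ln(\varepsilon\Delta_0/2)$ added for neighbours. We use four standard properties of finite ferromagnets.

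- In nonnegative fields, spin correlations are nonnegative and increase with every coupling and field (Griffiths [21]).
- In nonnegative fields, third cumulants are nonpositive (GHS [22]).
- The zeros of the partition function in $h$ are purely imaginary (Lee–Yang [23]).
- In zero field, for $0\in S$ and $z\notin S$, the Simon–Lieb inequality [24, 25] holds:

$$\langle\sigma_0\sigma_z\rangle\le\sum_{x\in S,\,y\notin S}\langle\sigma_0\sigma_x\rangle_S\,\tanh V_{xy}\,\langle\sigma_y\sigma_z\rangle .\tag{7}$$

The average $\langle\cdot\rangle_S$ retains only the couplings inside $S$. If we represent the field by bonds to an extra spin $*$ and take $z=*$, then (7) gives for the magnetization of the ring

$$M\le\rho(S)M+h\chi_S,\qquad \rho(S)=\sum_{x\in S,\ y\notin S\cup\{*\}}\langle\sigma_0\sigma_x\rangle_S\tanh V_{xy},\qquad \chi_S=\varepsilon\sum_{x\in S}\langle\sigma_0\sigma_x\rangle_S .\tag{8}$$

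By GHS, the magnetization $M_\beta$ of (6) is concave for $h\ge0$. Hence $\partial_hM_\beta\le1/h$, and $M_\beta\to M=p'$ locally uniformly for $h>0$. Concavity also gives $M\le\chi h$ and $\chi\le\liminf\chi_\beta$, where $\chi_\beta=\partial_hM_\beta|_{h=0}$. Since $p$ is Lipschitz in $\alpha$ and convex in $h$, the function $M$ is continuous in $\alpha$ for $h>0$.

GHS and $\hat W(0)=\alpha/s$ further imply $\partial_\alpha M_\beta\le s^{-1}M_\beta\,\partial_hM_\beta$. The field needed to produce a magnetization $m$ therefore decreases with $\alpha$ at a rate of at most $m/s$. Letting $\beta\to\infty$, we get for $\alpha'\ge\alpha$ and $h\ge0$

$$M(\alpha',h)\ge m\quad\Longrightarrow\quad M\big(\alpha,\,h+(\alpha'-\alpha)m/s\big)\ge m .\tag{9}$$

If $(\alpha'-\alpha)\chi(\alpha)<s$, then (9) and $M\le\chi h$ force $M(\alpha',0)=0$. This proves the lower bound in (4) and $\chi(\alpha_c)=\infty$. Since $\chi(0)=2/\Delta_0$, it also proves $\alpha_c\ge s\Delta_0/2$.

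Next we need an infrared bound of the type introduced for lattice models in [26]. Put

$$D(\nu)=\hat W(0)-\hat W(\nu)=\alpha\int_0^1\frac{\omega^{s-1}\nu^2}{\omega^2+\nu^2}\,d\omega\ \ge\ \frac{\alpha}{2s}\min\{|\nu|,1\}^s .\tag{10}$$

For every $h$ and every Matsubara frequency $\nu\neq0$ we claim

$$\mathcal G(\nu):=\int_0^\beta e^{i\nu t}\langle\sigma_0\sigma_t\rangle\,dt\le\frac1{D(\nu)+\nu^2/(2\Delta_0)} .\tag{11}$$

It suffices to treat finitely many modes, because their kernels approximate $W_\beta$ uniformly. Take a real eigenbasis of $H$ with Boltzmann weights $q_a$. Write $e=E_a-E_b$ and $d=(q_b-q_a)/e\ge0$, with $d=\beta q_a$ if $e=0$. The Matsubara function of two real symmetric operators is

$$\mathcal G_{AB}(\nu)=\sum_{a,b}A_{ab}B_{ab}\,d\,\frac{e^2}{e^2+\nu^2},$$

where the fraction is read as 1 at $\nu=0$.

Given the spin path, the coordinate $\varphi=-\frac12\sum_k\lambda_k(b_k+b_k^\dagger)$ is Gaussian with mean $W_\beta*\sigma$ and covariance $W_\beta$. For $F=\varphi-\hat W(0)\sigma_z$ this gives $\mathcal G_{F\sigma}=-D\mathcal G$ and $\mathcal G_{FF}=\hat W+D^2\mathcal G$. Also

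$$\sum(\sigma_z)_{ab}^2\,d\,e^2=\langle[\sigma_z,[H,\sigma_z]]\rangle=2\Delta_0\langle\sigma_x\rangle\le2\Delta_0 .$$

The Cauchy–Schwarz inequality now yields

$$\nu^2D^2\mathcal G^2\le\sum F_{ab}^2\frac{d\,\nu^2}{e^2+\nu^2}\ \sum(\sigma_z)_{ab}^2\frac{d\,e^4}{e^2+\nu^2}\le(D-D^2\mathcal G)(2\Delta_0-\nu^2\mathcal G).$$

Expanding the product gives (11).

Since $\sigma_t^2=1$, we have $1=M_\beta^2+\beta^{-1}\partial_hM_\beta+\beta^{-1}\sum_{\nu\ne0}\mathcal G(\nu)$. Letting $\beta\to\infty$ and then $h\downarrow0$, we find

$$M(\alpha,0)^2\ge1-\int\frac{d\nu}{2\pi}\,\frac1{D(\nu)+\nu^2/(2\Delta_0)} .\tag{12}$$

The integral vanishes as $\alpha\to\infty$, so $\alpha_c<\infty$. If $\alpha=as$ and $s\to0$, then $D(\nu)\to a$ for $\nu\ne0$. By (10) and dominated convergence the integral tends to $\sqrt{\Delta_0/(2a)}$, which is less than 1 for $a>\Delta_0/2$. This completes (v).

We now come to the main argument. Let $\alpha_0\le\alpha<\alpha_c$, so that $M(\alpha,0)=0$. For $0<\Lambda\le1$ let $W_<$ be the contribution of the modes $\omega<\Lambda$ to $W$, and put

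$$w=\hat W_<(0)=\alpha\Lambda^s/s .$$

The model without these modes is again ferromagnetic. We denote its partition function by $Z_{\beta,\Lambda}$ and its pressure by $p_\Lambda$.

Fix $h>0$ and let $Q=\frac12\iint W_{<,\beta}(t-u)(\sigma_t-M_\beta)(\sigma_u-M_\beta)\,dt\,du$. Expanding $Q$ gives the identity

$$Z_{\beta,\Lambda}(h+wM_\beta)\,e^{-\beta wM_\beta^2/2}=Z_\beta(h)\,\langle e^{-Q}\rangle ,$$

with the average taken in the full model. Since $\hat W_<\ge0$ we have $Q\ge0$. With Jensen's inequality this gives $e^{-\langle Q\rangle}\le\langle e^{-Q}\rangle\le1$.

The zero frequency contributes at most $w/(2\beta h)$ to $\langle Q\rangle/\beta$. For the other frequencies we use (11). Their sum is bounded by the corresponding integral, because $\hat W_</D$ decreases in $|\nu|$. By (10),

$$\limsup_{\beta\to\infty}\frac{\langle Q\rangle}\beta\le s\int_0^\Lambda d\omega\int\frac{d\nu}{2\pi}\,\frac{\omega^{1+s}\,(|\nu|^{-s}+1)}{\omega^2+\nu^2}\le R\Lambda,\qquad R=\frac s{\cos(\pi s/2)} .\tag{13}$$

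Consequently, with $M=M(\alpha,h)$,

$$0\le p(h)+\frac w2M^2-p_\Lambda(h+wM)\le R\Lambda .\tag{14}$$

By continuity this also holds at $h=0$, where $M=0$.

We express (14) through the effective potential

$$\Gamma(m)=\sup_h\,[hm-p(h)+p(0)] .$$

This function is convex, nonnegative, and nondecreasing for $m\ge0$. It is infinite for $m>1$, because $|\sigma_t|=1$. Define also

$$f(u)=\frac w2u^2-p_\Lambda(wu)+p_\Lambda(0),\qquad \Phi(u)=\min_m\Big[\Gamma(m)+\frac w2(u-m)^2\Big].$$

Since $M(\alpha,0)=0$, every $u>0$ can be written as $u=M+h/w$ with some $h>0$. As $h=w(u-M)$ is a subgradient of $\Gamma$ at $M$, the minimum is attained at $m=M$. Thus $\Phi(u)=hM-p(h)+p(0)+h^2/(2w)$. Subtracting (14) at $0$ from (14) at $h$ gives

$$|f(u)-\Phi(u)|\le R\Lambda\qquad\text{for all }u>0 .\tag{15}$$

For $0\le m\le u$ we also have

$$\min\Big\{\Gamma(m),\ \frac w2(u-m)^2\Big\}\le\Phi(u)\le\Gamma(u).\tag{16}$$

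The lower bound follows by distinguishing whether the minimizer lies above or below $m$.

The Lee–Yang theorem constrains the shape of $f$. We use it in product form, as in Newman's work [27]. Each lattice approximant of $Z_{\beta,\Lambda}(y)$ is even, of exponential type, and has only imaginary zeros. It is therefore a constant times $\prod_j(1+y^2/\theta_j^2)$ with real $\theta_j$. For $a>0$ the function $x^{-1}\ln(1+ax)=\int_0^a(1+vx)^{-1}dv$ is convex in $x>0$. Convexity survives the limits $\varepsilon\to0$ and $\beta\to\infty$, so

$$\psi(x)=f(\sqrt x)/x\quad\text{is concave for }x>0 .$$

Take $0<m\le1$, $0<\eta\le1/5$ and $u=2m(1+\eta)$. Concavity at the three points $\eta m^2<m^2<u^2$ gives

$$\psi(m^2)\ge\vartheta\,\psi(u^2)+(1-\vartheta)\,\psi(\eta m^2),\qquad \vartheta=\frac{(1-\eta)m^2}{u^2-\eta m^2}\ \ge\ (1-\eta)\frac{m^2}{u^2}.$$

We multiply by $m^2$ and apply (15) at each point. Using $\Phi(m)\le\Gamma(m)$ and $\Phi\ge0$, we obtain

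$$\Gamma(m)\ge(1-\eta)\frac{m^4}{u^4}\,\Phi(u)-\frac{3R\Lambda}\eta .$$

By (16), $\Phi(u)\ge\min\{\Gamma(2m),\,2w\eta^2m^2\}$. Also $(1-\eta)(1+\eta)^{-4}\ge1-5\eta$. The effective quartic coupling $g(m)=\Gamma(m)/m^4$ therefore satisfies

$$g(m)\ge(1-5\eta)\min\Big\{g(2m),\ \frac{w\eta^2}{8m^2}\Big\}-\frac{3R\Lambda}{\eta m^4}.\tag{17}$$

The function $g$ belongs to the full model, so $\Lambda$ and $\eta$ may be chosen anew for each $m$. Suppose that $g(2m)\ge b$ with $0<b\le1$, and choose

$$\eta=\big(b^{1-s}m^{2-4s}\big)^{1/(2+2s)},\qquad \Lambda=(8s/\alpha)^{1/s}\,\eta^2\,b\,m^4 .\tag{18}$$

Then $w\eta^2/(8m^2)=b$. The choice is admissible whenever $\eta$ is below a constant depending only on $s$ and $\alpha_0$. In that case (17) becomes

$$g(2m)\ge b\quad\Longrightarrow\quad g(m)\ge b\,(1-A\eta),\qquad A=5+3R\,(8s/\alpha_0)^{1/s}.\tag{19}$$

We iterate along $m_n=2^{-n}$ to prove $g(2m_n)\ge b_n$. Since $g(2)=\infty$, we may start with any $b_0\in(0,1]$. We need a sequence with admissible $\eta_n$ and $b_{n+1}\le b_n(1-A\eta_n)$. For sufficiently small $b_0$ the following choices work.

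- For $s>1/2$ take $b_n=b_0\,m_n^{(4s-2)/(1-s)}$. Then $\eta_n=b_0^{(1-s)/(2+2s)}$ for all $n$, while $b_{n+1}/b_n$ is a fixed number less than 1.
- For $s<1/2$ take $b_{n+1}=b_n(1-A\eta_n)$. Then $\eta_n\le b_0^{(1-s)/(2+2s)}\,2^{-n(1-2s)/(1+s)}$. Hence $A\sum_n\eta_n\le1/2$ and $b_n\ge b_0/2$.
- For $s=1/2$ take $b_n=b_0(n+1)^{-6}$. Then $\eta_n=b_0^{1/6}/(n+1)$, while $b_{n+1}/b_n\le1-1/(2n+2)$.

Monotonicity of $\Gamma$ fills in the values between the $m_n$. For $0<m\le1$ we conclude

$$\Gamma(m)\ge c\,m^{\delta+1}\quad(s\ne\tfrac12),\qquad \Gamma(m)\ge c\,m^4\ln^{-6}(e/m)\quad(s=\tfrac12).$$

Since $\Gamma(M)=hM-p(h)+p(0)\le hM$, it follows that

$$M(\alpha,h)\le Ch^{1/\delta},\tag{20}$$

with the extra factor $\ln^2(e/h)$ for $s=1/2$ and $h\le1$. The constant is uniform in $\alpha\in[\alpha_0,\alpha_c)$. By continuity in $\alpha$ at fixed $h>0$, the bound holds at $\alpha_c$ as well. Together with $M\le\chi h$, this proves the upper bounds in (i) and shows that $M(\alpha_c,0)=0$.

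For $\alpha>\alpha_c$ put $m=M(\alpha,0)$. Then (9) and (20) give $m\le C[(\alpha-\alpha_c)m]^{1/\delta}$, which is the upper bound in (3).

To finish (ii) we use the differential inequality of Aizenman, Barsky and Fernández [14]. The neighbour coupling diverges as $\varepsilon\to0$, so we need a version with $\tanh V_{xy}$ in place of $V_{xy}$. We derive it on the finite ring by the argument of Duminil-Copin and Tassion [25]. For a related inequality in the quantum Ising model see [28].

A current assigns an integer $n_b\ge0$ to every bond, including the bonds to $*$, and has weight $\prod_bV_b^{n_b}/n_b!$. Its sources are the vertices of odd degree, and it connects vertices along bonds with $n_b>0$. Let $[A,B;E]$ be the weight of pairs of currents with sources $A$ and $B$ whose sum has the property $E$. We normalize so that the sourceless pairs have total weight 1. With $xy=\{x\}\triangle\{y\}$, the switching lemma [22, 29] reads

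$$[A,xy;E]=[A\triangle xy,\emptyset;\,E,\ x\leftrightarrow y].$$

Let $P(S)$ be the sourceless weight of the event that $S$ is the set of sites not connected to $*$. On this event no current leaves $S$, and the currents inside $S$ are unconstrained. Inserting sources $0,x\in S$ therefore multiplies $P(S)$ by $\langle\sigma_0\sigma_x\rangle_S$. Switching gives

$$1-M^2=\sum_{S\ni0}P(S),\qquad \partial_hM=\sum_{S\ni0}P(S)\chi_S,\qquad \frac{\partial M}{\partial V_{xy}}=N_{xy}+N_{yx},$$

where $N_{xy}=[\{0,*\}\triangle xy,\emptyset;\ 0\leftrightarrow x,\ y\leftrightarrow*,\ 0\not\leftrightarrow*]$.

Now fix the set $T\ni y,*$ of vertices not connected to $0$. Compared with the sources $0x$ alone, the additional sources $y,*$ contribute a factor $M_T=\langle\sigma_y\sigma_*\rangle_T$. Requiring $y\leftrightarrow*$ without these sources contributes $M_T^2$. Since $M_T\le M$,

$$MN_{xy}\ge[0x,\emptyset;\ y\leftrightarrow*,\ 0\not\leftrightarrow*]=\sum_{S\ni0,x;\ y\notin S}P(S)\langle\sigma_0\sigma_x\rangle_S .$$

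Replace $\Delta_0$ by $e^{-2\tau}\Delta_0$ and $W$ by $e^\tau W$. Then $\partial_\tau V_{xy}\ge\tanh V_{xy}$ for all sites $x,y$, so that $M\partial_\tau M\ge\sum_{S\ni0}P(S)\rho(S)$. Multiplying (8) by $P(S)$ and summing over $S\ni0$, we obtain

$$M(1-M^2)\le M^2\,\partial_\tau M+h\,\partial_hM .\tag{21}$$

Let $h(\tau,m)$ be the inverse function of $M$. Along the curve $e^{2\tau}=r:=(1-m^2)^{-1}$, (21) says that $dh/dm\le h/[m(1-m^2)]$. Thus $h\sqrt{1-m^2}/m$ is nonincreasing along the curve, and its initial value is the inverse susceptibility. In the limit $\varepsilon\to0$, the model with parameters $\Delta_0/r$ and $r^{1/2}W$ therefore has magnetization at least $m$ in the field $r^{1/2}m/\chi_\beta$.

Rescaling time by $r$ restores $\Delta_0$ and multiplies the field by $r$. It turns the kernel into $r^{5/2}W(rt)\le r^{5/2}W(t)$. By Griffiths' inequality and $\chi\le\liminf\chi_\beta$,

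$$M\big(r^{5/2}\alpha,\ r^{3/2}m/\chi(\alpha)\big)\ge m\qquad(0<m<1).\tag{22}$$

At $\alpha=\alpha_c$ this is the lower bound in (3). For $\alpha<\alpha_c$ choose $m$ so that $r^{5/2}\alpha=\alpha_c$. Then $m^2\asymp\alpha_c-\alpha$, and (20) gives $m\le C(m/\chi)^{1/\delta}$. This is the upper bound in (4).

Finally, (22) and (9) show that $M(\alpha,\,C(m/\chi+m^3))\ge m$ for $m\le1/2$. Hence $M\ge c\min\{\chi h,h^{1/3}\}$ for $h\le1$, which is the lower bound in (2) for $s\le1/2$.

For $s>1/2$ the lower bound comes from the correlation function. The spectral representation shows that $G$ decreases in $|t|$. For $L\ge1$ put

$$Y_L=\int_{-L}^L\sigma_t\,dt,\qquad X_L=\int_{-L}^LG(t)\,dt .$$

We apply (7) and (8) to $S=[-L,L]$. We bound $\tanh V$ by 1 on the two neighbour bonds leaving $S$, and by $V$ on all other bonds. Then we let $\varepsilon\to0$ and $\beta\to\infty$. The result is

$$G(t)\le\int\mu_L(dy)\,G(t-y)\quad(t>L),\qquad M\le\rho_LM+h\chi_S,\qquad \chi_S\le X_L .$$

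The measure $\mu_L$ has atoms of mass $G(L)$ at $\pm L$ and density $\int_{-L}^LG(x)W(y-x)\,dx$ for $|y|>L$. Since $W(t)\le C|t|^{-1-s}$, its total mass satisfies

$$\rho_L\le2G(L)+C\int_0^LG(x)(L-x)^{-s}dx\le CL^{-s}X_L .$$

The last step uses that $G$ decreases while $(L-x)^{-s}$ increases. If $\rho_L\le1/8$, then $\chi\le2\chi_S\le2X_L$. Otherwise $X_L\ge cL^s$. In either case

$$X_L\ge c\min\{\chi,L^s\}.\tag{23}$$

In zero field $\langle Y_L^2\rangle\ge LX_L$, and $\cosh\sqrt x$ is convex in $x$. On the other hand, a field confined to $[-L,L]$ produces less magnetization than a uniform one. Passing to a subsequence of $\beta$ if necessary, we get

$$\ln\cosh\big(h\sqrt{LX_L}\big)\le\ln\langle e^{hY_L}\rangle_{h=0}\le2Lh\,M(\alpha,h).\tag{24}$$

Choose $L=h^{-2/(1+s)}$ and replace $X_L$ by its lower bound (23). The argument of $\cosh$ is then bounded, so $M\ge ch\min\{\chi,L^s\}$. Since $hL^s=h^{(1-s)/(1+s)}$, this completes the proof of (i).

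Now take $s>1/2$ and $\alpha=\alpha_c$, and consider $\tilde Y_L=L^{-(1+s)/2}Y_L$ as first $\beta$ and then $L$ tends to infinity. By (20), (23) and (24),

$$\langle\tilde Y_L^2\rangle\ge c,\qquad \ln\langle e^{z\tilde Y_L}\rangle\le C|z|^{2/(1+s)}\quad\text{for all real }z .$$

The laws of $\tilde Y_L$ are therefore tight, and both bounds pass to every limit point. Since $2/(1+s)<2$, no Gaussian law satisfies both. This proves (iv).

It remains to prove (5). Griffiths' inequality bounds the zero field correlation by the correlation in a field. Letting $h\downarrow0$ in (13), whose derivation also applies at $\alpha_c$, we obtain $\frac12\int W_<G\,dt\le R\Lambda$. Since $W_<(t)\ge c\Lambda^{1+s}$ for $|t|\le1/\Lambda$, it follows that

$$G(t)\le Ct^{s-1},\qquad X_t\le Ct^s .\tag{25}$$

For $a>1$ we have $X_{at}\le X_t+2atG(t)$. If $a$ is a large constant, (23) and (25) give $G(t)\ge ct^{s-1}$ for $1\le t\le\chi^{1/s}/a$. This settles the case $\alpha=\alpha_c$.

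Let $\alpha<\alpha_c$. The limit $h\downarrow0$ of (24) gives $\int G\,dt\le4\chi$. Choose $L=B\chi^{1/s}$ with a constant $B$ so large that $L\ge1$ and $\rho_L\le1/8$. For $t\ge4L$, splitting the $\mu_L$ integral at $|y|=t/2$ yields

$$G(t)\le\tfrac18G(t/2)+C\chi^2t^{-1-s}.$$

For $t\le4L$ the bound $G(t)\le C\chi^2t^{-1-s}$ follows from (25). Since $2^{1+s}/8<1/2$, induction over dyadic intervals extends it to all $t$.

For the reverse bound let $t\ge4L$. Keep only the couplings inside the two intervals of length $2L$ centred at $0$ and $t$, and a constant coupling $\kappa=W(2t)$ between them. Let $Y,Y'$ be their integrated spins. With averages in the two independent intervals, Griffiths' inequality gives

$$G(t)\ge\frac{\langle\sigma_0\sigma_t\,e^{\kappa YY'}\rangle}{\langle e^{\kappa YY'}\rangle}.$$

All terms in the expansion of the numerator are nonnegative, so it is at least $\kappa\chi_S^2\ge\kappa\chi^2/4$. By GHS, $\langle e^{zY}\rangle\le e^{vz^2/2}$ with $v=\langle Y^2\rangle\le8L\chi$. Applying this to both intervals bounds the denominator by $(1-\kappa^2v^2)^{-1/2}$. This is at most 2 for large $B$, because $\kappa v\le CB^{-s}$. Hence $G(t)\ge c\chi^2t^{-1-s}$. Monotonicity of $G$ covers the remaining range $\chi^{1/s}/a\le t\le4L$, and (iii) follows.

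We can now compare with the flow equation results of Ref. [4]. The transition at nonzero coupling is confirmed, and (5) confirms the $t^{-1-s}$ law in imaginary time throughout the untrapped phase. This law sets in only beyond the time $\chi^{1/s}$, which diverges at the transition. Neither the order parameter nor $1/\chi$ jumps there. Our argument stops at $s=1$, where $R$ diverges and a jump does occur [13].

The location of the transition also differs for small $s$. By (v), the critical $K$ vanishes like $s\Delta_0$, and raising the cutoff can only lower it. In Eq. (16) of Ref. [4] it grows like $\Delta_0/s$.

Some questions remain open. For $s>1/2$, (3) and (4) only bound the exponents of the order parameter and the susceptibility. At $s=1/2$ we have not determined the logarithmic correction. We have not proved pointwise decay in real time.

The proof of (20) also applies to the discrete chain with couplings $n^{-1-s}\propto\int_0^\infty\omega^se^{-\omega n}d\omega$. There the infrared bound of [26] gives (13) with a different constant, and the steps from (14) to (20) are unchanged.
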